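\documentclass[aps,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\begin{document}

\title{Directed Percolation and the Jamming Transition in a Traffic Flow Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The four-state traffic automaton of Biham, Middleton and Levine (their
Model III) is studied rigorously. A sharp transition is proved to separate a
phase in which every car keeps moving forever from a phase in which every car
stops. When the two kinds of cars are placed independently, the critical
density of each kind is exactly the threshold of directed bond percolation.
When they are placed without overlap, no car gets stuck at any density below
one. The results hold on the infinite lattice and on large periodic lattices
with coprime sides.
\end{abstract}

\maketitle

Traffic in a city differs from traffic on a highway in that streams of cars
must cross. A queue in one street can close a second street, whose queue
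closes a third. A basic question is whether such local obstructions always
clear, or whether they can link up into a jam that never dissolves.
Simulations cannot settle this question, since a jam might appear only in
systems larger, or at times longer, than those that can be reached.

The standard cellular automata for this problem are the three models of
Biham, Middleton and Levine (BML) \cite{bml}. In Models I and II, where a site
holds at most one car, BML observed a sharp jamming transition. They could not
decide whether its critical density stays positive in the infinite system.
For Model III, where crossing cars may share a site, their preliminary
simulations suggested a continuous transition like that of a single lane.
Later simulations of Model I revealed partially jammed states \cite{dsouza}.
Rigorous results are few (see Ref.~\cite{hbk} for a recent account). Angel,
Holroyd and Martin \cite{ahm} proved that Model I and several variants jam at
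densities close enough to one. They conjectured that a nontrivial critical
density separates this phase from one in which all cars move infinitely often.
Austin and Benjamini \cite{ab} proved that fewer than $N/2$ cars on an
$N\times N$ lattice always reach free flow, but this corresponds to a density
that vanishes as $N$ grows. To our knowledge, a moving phase has not been
established for uniformly random initial states of positive density in any of
the three models, and no jamming threshold has been determined.

In this paper we do both for Model III. We prove the analog of the conjecture
of Ref.~\cite{ahm} for this model and identify the critical density exactly.
The proof rests on a deterministic property of the dynamics: a permanent jam
that is not seeded in the initial state can be created only by assembling a
perfect, endless diagonal staircase of cars in a single time step.

The model is defined on the square lattice $\mathbb{Z}^2$, or on an
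$M\times N$ lattice with periodic boundary conditions and $M,N\ge3$. A site may
be empty, or it may hold a right arrow, an up arrow, or one of each. A right
arrow at $z$ {\it faces} the site $z+e_1$ and an up arrow faces $z+e_2$, where
$e_1=(1,0)$ and $e_2=(0,1)$. In step $t=1,2,\dots$ every arrow that faces a
site which was empty at time $t-1$ moves into that site, and all other arrows
stay in place. In particular, two arrows that face the same empty site enter it
together. An arrow is {\it stuck} if it makes only finitely many moves.

We consider two ensembles of initial states. In both, different sites are
independent and each type of arrow has density $\rho=p/2$. In the
{\it exclusive} ensemble, which is the one used for Models I and II, a site
holds a right arrow or an up arrow with probability $p/2$ each and is otherwise
empty, with $0<p<1$. In the {\it independent} ensemble the two types are placed
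independently of each other, so that all four states occur and $0<p<2$.

It is useful to draw each arrow as a directed bond from its own site to the
site that it faces. Let $G_t$ be the resulting directed graph at time $t$. Its
paths are the chains of blocked cars considered in Refs.~\cite{ahm,shi}. Let
$\tau_t(z)$ be the supremum of the number of bonds in a directed path of $G_t$
that starts at $z$. Thus $\tau_t(z)=0$ exactly when $z$ is empty. Since at most
two bonds leave each site, $\tau_t(z)=\infty$ exactly when an infinite path
starts at $z$. On a periodic lattice we allow paths to revisit sites, so an
infinite path exists exactly when there is a directed cycle. On $\mathbb{Z}^2$
we write $\tau=\tau_0(0)$ and $\theta=P(\tau=\infty)$.

In the independent ensemble $G_0$ is directed bond percolation with parameter
$\rho$. We use the following known facts about it \cite{durrett,critical}.
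There is a threshold $\rho_c$, with $1/2<\rho_c\le2/3$, such that $\theta=0$
for $\rho\le\rho_c$ and $\theta>0$ for $\rho>\rho_c$. Moreover, there are
positive constants $C$ and $\gamma$, depending on $\rho$, such that for all $L$
\begin{align}
P(\tau\ge L)&\le Ce^{-\gamma L} \qquad (\rho<\rho_c), \label{sub}\\
P(L\le\tau<\infty)&\le Ce^{-\gamma L} \qquad (\rho>\rho_c). \label{super}
\end{align}
In the exclusive ensemble at most one bond leaves each site, so
$P(\tau\ge L)=p^L$. Hence $\theta=0$, and the bound (\ref{sub}) holds, for
every $p<1$.

Our main result concerns the infinite system.

{\bf Theorem 1.} {\it Let the initial state on $\mathbb{Z}^2$ have a
translation invariant distribution that is ergodic under each of the shifts
$e_1$, $e_2$ and $e_1+e_2$. If $\theta=0$, then with probability one no arrow
is stuck. If $\theta>0$, then with probability one every arrow is stuck.}

The hypothesis holds whenever the sites are independent and identically
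distributed, with equal or unequal densities of the two types. It follows that
the exclusive ensemble does not jam at any $p<1$, in contrast with Model I. The
independent ensemble has a single jamming transition, located at
\begin{equation}
p_c=2\rho_c . \label{pc}
\end{equation}
All arrows move forever for $p\le p_c$, including the critical point itself,
and all arrows stop for $p>p_c$. The published numerical estimate
$\rho_c\approx0.6447$ \cite{jensen} gives $p_c\approx1.289$.

For finite systems we take the long time limit first, as in Ref.~\cite{bml}.
The motion is then eventually periodic, so an arrow that is not stuck has a
positive asymptotic velocity. Let $g$ be the greatest common divisor of $M$ and
$N$. For example, $g=1$ for an $(N+1)\times N$ lattice.

{\bf Theorem 2.} {\it (a) Let $g\le2$. For every initial state, some arrow is
stuck if and only if $G_0$ contains a directed cycle.

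(b) Let $M,N\to\infty$ with $g\le2$ and with $M/N$ bounded away from $0$ and
$\infty$. In the independent ensemble with $p<p_c$, and in the exclusive
ensemble with $p<1$, the probability that every arrow has positive asymptotic
velocity tends to one.

(c) In the same limit, but for any $g$, the probability that every arrow is
stuck tends to one in the independent ensemble with $p>p_c$.}

To prove these theorems we need two deterministic lemmas, which hold on both
the infinite and the periodic lattice. The first gives the exact time needed to
clear a site.

{\bf Lemma 1.} {\it An arrow that faces $z$ at time $t$ makes its next move in
step $t+\tau_t(z)+1$. It never moves again if $\tau_t(z)=\infty$.}

{\it Proof.} A site that is occupied at time $t$ receives no arrow in step
$t+1$. It keeps exactly those arrows that face sites occupied at time $t$. Now
let $z$ be occupied at time $t$, and apply this observation to the successive
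sites of a path from $z$. We find that the paths from $z$ in $G_{t+1}$ are
exactly the paths from $z$ in $G_t$ that end at an occupied site. These are the
paths that can be extended by one more bond in $G_t$. Hence
$\tau_{t+1}(z)=\tau_t(z)-1$, where $\infty-1=\infty$. The first time, from $t$
on, at which $z$ is empty is therefore $t+\tau_t(z)$, and the arrow enters in
the next step. $\square$

Thus some arrow is stuck if and only if some $G_t$ contains an infinite path.
The difficulty is that $G_t$ becomes correlated as the system organizes itself,
and its distribution is not known. The second lemma makes it unnecessary to
know this distribution. Call a site {\it fresh} at time $t\ge1$ if it is empty
at time $t-1$ and occupied at time $t$. A {\it fresh staircase} is a path of
$G_t$ whose bonds all start at fresh sites and point alternately right and up.

{\bf Lemma 2.} {\it Every path of $G_t$, $t\ge1$, consists of a fresh staircase
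followed by a path of $G_{t-1}$. Either part may be absent.}

{\it Proof.} Let the path be $z_0\to z_1\to\cdots$, and suppose that one of its
bonds $z_k\to z_{k+1}$ starts at a site that is not fresh. Then $z_k$ was
occupied at time $t-1$ and received nothing in step $t$. So the arrow that forms
this bond was already at $z_k$, and the bond belongs to $G_{t-1}$. If any arrow
had entered $z_{k+1}$ in step $t$, this arrow would have entered with it. Hence
$z_{k+1}$ is not fresh either. By induction, the whole path from $z_k$ onward
belongs to $G_{t-1}$.

It remains to examine the bonds before the first such $z_k$, or all the bonds if
there is no such site. They start at fresh sites. Suppose that two consecutive
ones, $z_j\to z_{j+1}$ and $z_{j+1}\to z_{j+2}$, have the same direction $e_i$.
Since $z_{j+1}$ is fresh, the arrow that forms the second bond arrived in step
$t$, and it came from $z_{j+1}-e_i=z_j$. This is impossible, because $z_j$ is
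fresh and so was empty at time $t-1$. The directions therefore alternate.
$\square$

The first half of this argument is akin to a principle used in distributed
computing, that turning a sink of a directed graph into a source creates no
cycle \cite{reversal}. Here neighboring sites can be filled simultaneously, so
that cycles can in fact be created. The second half shows that, with only two
directions available, this can happen in just one shape. Indeed, Lemma 2 leaves
two possibilities for an infinite path of $G_t$. Either it ends in an infinite
path of $G_{t-1}$, or it is an infinite fresh staircase. In the second case its
starting site $z$ has the property that
\begin{equation}
z+k(e_1+e_2)\ \text{ is fresh at time $t$ for all } k\ge0 . \label{ray}
\end{equation}

{\it Proof of Theorem 1.} Fix $t\ge1$. The dynamics commutes with translations,
so the probability $f$ that a site is fresh at time $t$ is the same for all
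sites. We have $f<1$. Otherwise the whole lattice would almost surely be empty
at time $t-1$, and no site could be occupied at time $t$. By the ergodic theorem
for the shift $e_1+e_2$, the fraction of fresh sites along a given diagonal ray
is almost surely $f$. The event (\ref{ray}) thus has probability zero. There are
countably many pairs $(z,t)$, so with probability one it never occurs.

If $\theta=0$, then $G_0$ almost surely has no infinite path. By induction on
$t$, neither does any $G_t$, and by Lemma 1 no arrow is stuck.

If $\theta>0$, we apply the ergodic theorem to the shifts $e_1$ and $e_2$.
Almost surely every arrow has a site $z$ with $\tau_0(z)=\infty$ somewhere ahead
of it in its own row or column. Such a site is never empty. The arrow cannot
enter it and so makes only finitely many moves. $\square$

{\it Proof of Theorem 2.} (a) On the periodic lattice the multiples of $e_1+e_2$
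are exactly the sites $(x,y)$ with $x-y\equiv0\pmod g$. An infinite fresh
staircase therefore covers all sites in two consecutive residue classes of $x-y$
modulo $g$. For $g\le2$ this would make every site fresh, which is impossible.
So if $G_0$ has no cycle then no $G_t$ has one, and no arrow is stuck.
Conversely, the arrows of a cycle never move.

(b) Let $n=\min(M,N)$. For $L<n$ the events $\tau_0(z)\ge L$ and $\tau_0(z)=L$
depend only on the box $z+\{0,\dots,L\}^2$, and they have the same probabilities
as on $\mathbb{Z}^2$. A cycle implies that $\tau_0(z)\ge n-1$ for some $z$. By
(\ref{sub}) this has probability at most $MNCe^{-\gamma(n-1)}$, which tends to
zero. The claim now follows from (a).

(c) Put $L=\lfloor\sqrt n\rfloor$. If $G_0$ has no cycle, then $\tau_0$ is
finite everywhere and decreases by exactly one at each bond of a longest path.
So either $\tau_0<L$ at all sites, or $\tau_0=L$ at some site. The lattice
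contains $\lfloor n/(L+1)\rfloor^2$ disjoint boxes of the above form. The lower
left corner of each has $\tau_0\ge L$ with probability at least $\theta$,
independently of the others. Together with (\ref{super}) this gives
\begin{equation}
P(G_0\text{ has no cycle})\le
(1-\theta)^{\lfloor n/(L+1)\rfloor^2}+MNCe^{-\gamma L}\longrightarrow0 .
\end{equation}
A cycle made of one type of arrow fills a row or a column, which has probability
at most $N\rho^M+M\rho^N\to0$. A cycle that contains both types winds around the
lattice in both directions. It then places a permanently occupied site in every
row and every column, and all arrows are stuck \cite{fixed}. $\square$

The condition $g\le2$ in part (a) cannot be weakened. For $g\ge3$, put right
arrows on the sites with $x-y\equiv-1$ and up arrows on those with $x-y\equiv2$
modulo $g$. No arrow is blocked initially, yet all are stuck after one step. On
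the $N\times N$ lattice the simultaneous arrival of $2N$ arrows on a closed
staircase is the only way in which a first cycle can be created. It is unlikely
to occur before times of order $N/\ln N$ \cite{square}, but we have not excluded
it at later times.

BML remarked that jamming resembles percolation. In Model III the connection is
exact, and it extends beyond the value of the threshold. In the independent
ensemble on $\mathbb{Z}^2$, the variable $\tau_0(z)$ is independent of the
arrows that face $z$. By Lemma 1, the fraction of arrows that have not yet moved
at time $t$ is therefore $P(\tau\ge t)$, the survival probability of directed
percolation. The fraction that never move at all is $\theta$, while the fraction
that eventually stop jumps from $0$ to $1$ at $p_c$. The distance that an arrow
travels before it stops diverges in probability as $p$ decreases to $p_c$. To
see this, note that the probability that a given arrow makes at least $k$ moves
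by time $t$ is a polynomial in $\rho$. At $\rho_c$ it tends to one as
$t\to\infty$, by Theorem 1.

The transition does not depend on updating all sites together. Suppose that only
a set $A_t$ of sites is active in step $t$, and that each active empty site
admits all the arrows that face it. Assume that every site is active infinitely
often and that each $A_t$ misses at least one row entirely. Examples are random
sequential updating of the sites, and parallel updating in which one boundary
row is treated in a separate step. {\it For every such schedule, Theorem 2 holds
with no condition on $g$, and in particular on the $N\times N$ lattice}, with
the conclusion of (b) read as ``no arrow is stuck.''

Indeed, the proof of Lemma 2 is unchanged. An infinite fresh staircase would
meet every row, so none occurs, and a first cycle is never created. In place of
Lemma 1, suppose that an arrow faces $z$ at all times from $t$ on. Then nothing
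enters $z$ after time $t$. The site $z$ cannot become empty, since it would stay
empty until its next activation and then admit the arrow. So $z$ holds an arrow
that also never moves after time $t$. Repeating this argument gives an infinite
path in $G_t$, and hence a cycle in $G_0$. This proves (a), and the proofs of
(b) and (c) are as before.

If the schedule is set by a traffic light, we can also bound the velocity at all
times. Let $N$ be even, and on the $N\times N$ lattice let the sites with
$x+y\equiv t\pmod2$ be active in step $t$. Say that a site {\it opens} in step
$t$ if it is active and was empty at time $t-1$. Suppose that $G_0$ has no
cycle, and let $W_t(z)$ be the number of steps from time $t$ until $z$ next
opens. If $z$ is empty then $W_t(z)\le2$. If $z$ is occupied then
$W_t(z)=1+\max W_t(z')$, the maximum being over the sites $z'$ that its arrows
face, because $z$ is active in the step after its last arrow leaves. In
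particular $W_0(z)\le\tau_0(z)+2$. A site that does not open in step $t$ has
$W_t=W_{t-1}-1$. If $z$ does open, then its neighbors do not, and so
\begin{equation}
W_t(z)\le\max\{2,\ W_{t-1}(z+e_1),\ W_{t-1}(z+e_2)\}.
\end{equation}
Thus $W_t$ never exceeds $2+\max_z\tau_0(z)$. For $p<p_c$ the bound (\ref{sub})
shows that this is at most $2+(3/\gamma)\ln N$ with probability tending to one.
Every arrow then moves at least once in every interval of this length, forever.
For $p>p_c$ all arrows stop with probability tending to one, by the proof of
Theorem 2(c).

Returning to parallel updating on $\mathbb{Z}^2$, we can compare the model with
a single lane of density $\rho$. There the asymptotic velocity is
$\min\{1,(1-\rho)/\rho\}$ \cite{bml}. In two dimensions the density $\rho$ of
each type is conserved, so the density of empty sites never exceeds $1-\rho$.
Each empty site admits at most one arrow of each type, and the average velocity
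therefore satisfies $\overline v\le(1-\rho)/\rho$ in every step. Since
$\rho_c>1/2$, the independent ensemble has a congested regime $1<p\le p_c$ in
which no arrow is stuck and yet free flow is never approached. In one dimension
congested flow persists for all $1/2<\rho<1$. In two dimensions it is cut off at
$\rho_c\le2/3$.

In summary, we have proved that Model III has a sharp jamming transition in the
infinite system, located exactly at the threshold of directed bond percolation,
and that it does not jam from random initial states without overlaps at any
density below one. We have not shown that the velocity below the threshold stays
bounded away from zero in the infinite system. Nor have we settled the low
density behavior of Models I and II. In those models an arrow can be left facing
a site that its competitor has just entered. This is the event that Lemma 2
excludes, and the one that Ref.~\cite{ahm} uses to construct jams. Removing it
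leaves a system in which crossing streams still block one another, but in which
the final outcome can be read from the initial state.

\begin{thebibliography}{99}
\bibitem{fixed} The failure probabilities in (b) and (c) decay faster than any
power of $n$. The event that there are exactly $\lfloor\rho MN\rfloor$ arrows of
each type has probability of order $1/(MN)$. Both statements therefore remain
true when the numbers of arrows are fixed in this way.
\bibitem{square} In either ensemble a site is occupied with probability between
$p/2$ and $p$ at all times. It is therefore fresh with probability at most
$\min(p,1-p/2)\le2/3$. Whether it is fresh at time $t$ depends only on the
initial state within lattice distance $t$. A diagonal contains
$\lfloor N/(t+1)\rfloor$ sites for which these neighborhoods are disjoint. The
probability that one of the $N$ diagonals is entirely fresh at time $t$ is thus
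at most $N(2/3)^{\lfloor N/(t+1)\rfloor}$. The sum over all $t$ with
$t+1\le N/(6\ln N)$ is at most $\frac32N^{2-6\ln(3/2)}$, which tends to zero.
\end{thebibliography}

\end{document}
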